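\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\av}{av}

\title[Extended eigenvectors of Toeplitz matrices]{Extended eigenvectors of Toeplitz matrices subject to short range Gaussian perturbations}
\author{Claude}
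\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider non-self-adjoint Toeplitz band matrices on large cubes in $\Z^d$, $d\ge3$, with a complex Gaussian perturbation of arbitrarily small strength and of large but fixed range. For every symbol we prove that the eigenvectors are extended, uniformly in the volume, on compact subsets of an open set carrying the whole Weyl measure. More precisely, the correlator of the biorthogonal eigenvector densities has long range order, and the product $G(x,y)G(y,x)$ of Green functions is of order one for most pairs of sites. In the tails of the spectrum both quantities decay, so the model has an Anderson transition. The proof turns the pseudospectrum of the unperturbed matrix into rows of pure noise, and then shows that the null vector obtained by deleting such a row hardly remembers where the row was.
\end{abstract}
\maketitle
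\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}\label{int}

Fix $d\ge3$ and coefficients $a_\nu\in\C$, $\nu\in\Z^d$, of which only finitely many are non-zero. The operator
\[
p(\tau)=\sum_\nu a_\nu\tau^\nu,\qquad \tau^\nu u(x)=u(x-\nu),
\]
is normal on $\ell^2(\Z^d)$. Its symbol is $p(e^{-i\xi})=\sum a_\nu e^{-i\nu\cdot\xi}$. The \emph{Weyl measure} $\mu$ is the image, under the symbol, of the normalized Lebesgue measure on $(\R/2\pi\Z)^d$. For a cube $I\subset\Z^d$ with $n$ points we form the Toeplitz matrix
\[
P=1_I\,p(\tau)\,1_I .
\]

In general $P$ is far from normal and its spectrum is very unstable. For $d=1$, Sj\"ostrand and Vogel \cite{SjVo21} proved that a small Gaussian perturbation forces the eigenvalues to follow $\mu$. Their perturbation couples all pairs of sites equally and vanishes as $n\to\infty$. Disorder in an extended medium is local and does not depend on the size of the sample. The main question is then whether the eigenvectors are localized or extended. Theorem \ref{main} below shows that for $d\ge3$ they are extended, for every symbol and every strength of the noise, once the range of the noise exceeds a constant.

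\subsection{Short range Gaussian perturbation}
Let $W,L\ge1$ be integers and take $I=[0,WL[^d\cap\Z^d$. We divide $I$ into \emph{cells}
\[
I_b=(Wb+[0,W[^d)\cap\Z^d,\qquad b\in\Lambda=[0,L[^d\cap\Z^d ,
\]
each with $N=W^d$ sites, so that $n=N|\Lambda|$. We write $[x]=b$ when $x\in I_b$. On $\Z^d$ we use the $\ell^1$ norm. Fix $\kappa>0$ and $\beta$ with
\begin{equation}\label{beta}
0<\beta\le1,\qquad \beta<\frac{d-2}{2}.
\end{equation}
Then $\varrho(a,b)=\kappa|a-b|^\beta$ is a distance on $\Lambda$, and we put $\varrho_{xy}=\varrho([x],[y])$. With independent variables $g_{xy}\sim\mathcal N_\C(0,1)$, let
\begin{equation}\label{model}
Q(x,y)=N^{-1/2}e^{-\varrho_{xy}/2}g_{xy},\qquad P^\delta=P+\delta Q,\qquad\delta>0 .
\end{equation}
The variances in a row of $Q$ have a sum bounded independently of $W$ and $L$. Thus $\delta$ is the strength of the noise and $W$ is its range. Both are fixed, and all estimates will be uniform in $L$.

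\subsection{Extended eigenvectors}
Almost surely the eigenvalues $\lambda$ of $P^\delta$ are simple. Let $u$, $v$ be right and left eigenvectors and let $\Pi_\lambda$ be the spectral projection. The shape of $u$ alone says little about localization: conjugation by $e^{\omega\cdot x}$ takes $P$ to another Toeplitz matrix and can push $u$ to the boundary. Following Hatano and Nelson \cite{HaNe98}, we use the \emph{biorthogonal density}
\[
\pi_\lambda(x)=\Pi_\lambda(x,x)=\frac{u(x)\overline{v(x)}}{(u|v)},
\]
which is invariant under all diagonal conjugations. Its weight and its participation number are
\[
m_\lambda=\sum_x|\pi_\lambda(x)|^2,\qquad
\cP_\lambda=\frac1{m_\lambda}\Big(\sum_x|\pi_\lambda(x)|\Big)^2\in[1,n].
\]
If $|\pi_\lambda|$ is constant on $M$ sites and zero elsewhere, then $\cP_\lambda=M$. For a Borel set $\Omega\subset\C$, of area $|\Omega|$, the \emph{eigenvector correlator} is
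\[
\cC_\Omega(x,y)=\E\sum_{\lambda\in\sigma(P^\delta)\cap\Omega}|\pi_\lambda(x)\pi_\lambda(y)| .
\]
We work in the open set
\begin{equation}\label{Sigma}
\Sigma_\delta=\Big\{z\in\C;\ \delta^2\int\frac{\mu(dw)}{|w-z|^2}>1\Big\},
\end{equation}
familiar from deformed i.i.d.\ matrices \cite{BoCa16}. We have $\mu(\Sigma_\delta)=1$ for every $\delta>0$. Indeed, $\liminf_{r\to0}r^{-2}\mu(D(z,r))>0$ for $\mu$-almost every $z$, and at such points the integral diverges.

\begin{theo}\label{main}
Let $d\ge3$, assume \eqref{beta}, let $\delta>0$ and let $\cK\subset\Sigma_\delta$ be compact. There is a $W_0$, and for each $W\ge W_0$ a constant $C$, such that for all $L\ge1$ and all Borel sets $\Omega\subset\cK$,
\begin{equation}\label{m1}
\frac{|\Omega|}{C}\le\frac1{n^2}\sum_{x,y}\cC_\Omega(x,y)\le\frac1n\sum_x\cC_\Omega(x,x)\le C|\Omega| .
\end{equation}
Most of the weight is carried by eigenvalues with participation number of order $n$: for $0<\varepsilon<1$,
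\begin{equation}\label{m2}
\E\sum_{\lambda\in\Omega,\ \cP_\lambda\le\varepsilon n}m_\lambda\le\frac{C}{\ln(1/\varepsilon)}\,\E\sum_{\lambda\in\Omega}m_\lambda .
\end{equation}
Moreover, for $1\le M<n$,
\begin{equation}\label{m3}
\E\,\#\{\lambda\in\sigma(P^\delta)\cap\cK;\ \cP_\lambda\le M\}\le\frac{CMn}{\ln(n/M)} .
\end{equation}
\end{theo}

The same matrix is localized in the tails of its spectrum.

\begin{prop}\label{loc}
For all $\delta>0$ and all large $W$ there is an $R$ with the following property. For every compact $\cK\subset\{|z|\ge R\}$ there is a $C$ such that for all $L$ and all Borel sets $\Omega\subset\cK$,
\[
\frac1n\sum_x\cC_\Omega(x,x)\ge\frac{|\Omega|}C,\qquad
\cC_\Omega(x,y)\le C|\Omega|\,e^{-\varrho_{xy}/6}.
\]
\end{prop}

Suppose that the differential of the symbol has real rank $2$ somewhere. The values taken at such points form an open set of full $\mu$-measure, contained in every $\Sigma_\delta$. By the Weyl law of Section \ref{emp}, we can then choose $\cK$ so that, for $\delta$ small and $W$ large, it contains on average all but an arbitrarily small fraction of the eigenvalues.

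\subsection{The Green function and related results}
Theorem \ref{main} is deduced from an estimate for $G=G(z)=(P^\delta-z)^{-1}$ at a fixed point $z$.

\begin{theo}\label{main2}
Under the assumptions of Theorem \ref{main}, for $W\ge W_0$, all $L\ge1$ and all $z\in\cK$,
\[
\frac1{n^2}\sum_{x,y}\E\,\big|\ln|G(x,y)G(y,x)|\big|\le C .
\]
\end{theo}

\begin{remark}\rm
The Toeplitz structure enters the two theorems only through the conditions (H1), (H2) of Section \ref{unp}. They therefore hold for any bounded matrix of finite range with sufficiently many small singular values in each cell. No symmetry or translation invariance is needed. We do not treat $d=2$, diagonal noise or noise of strictly finite range, and we do not locate the mobility edge. The bound $\cP_\lambda\asymp n$ is proved in the weighted sense \eqref{m2}; without weights we only have \eqref{m3}.
\end{remark}

For $d=1$ and mean field noise, the eigenvalues are described in \cite{SjVo21,BaPaZe20}, and Basak, Vogel and Zeitouni \cite{BaVoZe23} proved localization of the eigenvectors for small noise. The Hatano--Nelson model \cite{HaNe98,GoKh98} has a transition already for $d=1$, but it is driven by a current around a ring and disappears for Toeplitz boundary conditions. Han \cite{Ha26} studies Poisson and Ginibre statistics for non-Hermitian block band matrices on a ring. For $d=3$, a non-Hermitian Anderson transition has been observed numerically \cite{HuSh20,LuOhSh21}; see the survey \cite{KaRy26}. In the self-adjoint case, absolutely continuous spectrum at weak disorder was recently announced in \cite{Op26}, and \cite{YaYi26} treats finite volumes with disorder tending to zero. Our proof is independent of these works. We know of no earlier proof of extended states, uniformly in the volume, for non-self-adjoint Toeplitz matrices with weak local noise.

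The proof has three steps. First, a unitary operation on the rows of each cell produces, in most cells, many rows that are centered Gaussian vectors (Section \ref{cell}). Second, we delete one of these rows and study the null vector. Its law is multilinear in the rows, so it can be sampled from a randomly perturbed lattice with one point missing (Section \ref{null}). Third, for $d\ge3$ such a configuration carries little information on the location of the missing point (Section \ref{hide}). The null vector therefore cannot be concentrated near the deleted row (Section \ref{lb}).

The multilinear form of the Kac--Rice formula is classical for random polynomial systems \cite{MaRo04}, and Fyodorov \cite{Fy25} applied Kac--Rice formulas to non-Hermitian eigenvectors. The third step is a quantitative version, with random vacancies, of a theorem of Peres and Sly \cite{PeSl14}. We use their idea of shifting points along a random path, together with the unpredictable paths of \cite{BePePe98,HaMo98}. Such paths also give long range order in \cite{GaSp22}. Proposition \ref{loc} is proved by the method of Aizenman and Molchanov \cite{AiMo93}.

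\section{The unperturbed operator}\label{unp}

Let $z\in\cK$ and put $A=P-z$, $H=A+\delta Q$. For $W$ larger than the range of $p(\tau)$,

\medskip\noindent
(H1)\quad $|A(x,y)|\le C_0$ for all $x,y$, and $A(x,y)=0$ when $|[x]-[y]|>d$.
\medskip

For $b\in\Lambda$, let $D_b$ be the diagonal $n\times n$ matrix with entries $\delta N^{-1/2}e^{-\varrho(b,[y])/2}$. The rows of $H$ in the cell $b$ form the $N\times n$ matrix
\begin{equation}\label{rows}
H_b=(\Xi_b+X)D_b,\qquad \Xi_b=(A(x,y))_{x\in I_b,\,y\in I}\,D_b^{-1},
\end{equation}
where $X$ is \emph{standard}, meaning that it has independent $\mathcal N_\C(0,1)$ entries.

\begin{lemma}
If $\cK\subset\Sigma_\delta$ is compact, there is an $\eta\in]0,1]$ such that for all large $W$, all $L$ and all $z\in\cK$,

\medskip\noindent
{\rm(H2)}\quad $\tr(\Xi_b\Xi_b^*+\eta^2N)^{-1}\ge(1+\eta)^2$ for every $b\in\Lambda$.
\end{lemma}

\begin{proof}
Let $C_W$ be $p(\tau)$ acting on $\ell^2((\Z/W\Z)^d)\simeq\ell^2(I_b)$. It is normal, with eigenvalues $p(e^{-i\xi})$, $\xi\in(2\pi/W)\Z^d$. The matrix $\delta N^{-1/2}\Xi_b$ differs from $C_W-z$, extended by zero columns, in $\mO(W^{d-1})$ rows. By interlacing, the trace in (H2) converges, uniformly as $W\to\infty$, to
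\[
\delta^2\int\frac{\mu(dw)}{|w-z|^2+\delta^2\eta^2}.
\]
The open sets where this exceeds $(1+\eta)^2$ increase to $\Sigma_\delta$ as $\eta\searrow0$. One of them contains $\cK$.
\end{proof}

\section{Determinants}\label{det}

This section uses only (H1), so $\cK$ may be any compact set. The constants may depend on $W$, but not on $L$ or $z\in\cK$. Almost surely all minors of $H$ are non-zero. We shall use that a complex Gaussian variable $\zeta$ with variance $s$ and any mean satisfies $\E|\zeta|^{-1}\le\sqrt{\pi/s}$. Also, for $Y\ge0$, $t\ge0$ and $1\le r<\infty$,
\begin{equation}\label{logmom}
\E Y\le Ce^{t}\quad\Longrightarrow\quad\|\ln^+Y\|_{L^r}\le C_r(1+t).
\end{equation}

\subsection{Ratios of minors}
\begin{lemma}\label{exch}
Let $D$ be a minor of $H$, and let $D'$ be the minor obtained by replacing the column $y$ by the column $y'$. Then $\E|D'/D|\le Ce^{\varrho_{yy'}/2}$. The same holds for rows.
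\end{lemma}

\begin{proof}
Condition on the common columns. Then $D=\sum_x c_xH(x,y)$ and $D'=\pm\sum_xc_xH(x,y')$ with the same coefficients $c_x$. These are independent Gaussian variables. Their variances $s$, $s'$ satisfy $s'\le e^{\varrho_{yy'}}s$ by the triangle inequality. By (H1) the mean of $D'$ is $\mO(\sqrt{s'})$. Hence $\E|D'|\,\E|D|^{-1}\le C\sqrt{s'/s}$.
\end{proof}

Write $G_{ba}=1_{I_b}G1_{I_a}$ for the $N\times N$ blocks of $G$. Two entries of the same block are related by one exchange of rows and one of columns, each within a cell. Thus
\begin{equation}\label{entry}
\E\ln\frac{\|G_{ba}\|}{|G(y,x)|}\le C,\qquad y\in I_b,\ x\in I_a .
\end{equation}

Let $\cN_a$ be the common kernel of the rows of $H$ outside the cell $a$. It is the range of $G1_{I_a}$. For each $b$, the restriction map $\cN_a\to\ell^2(I_b)$ is bijective, and $G_{ca}G_{ba}^{-1}$ sends $u|_{I_b}$ to $u|_{I_c}$ for $u\in\cN_a$. In particular this matrix depends only on the rows outside $a$. For $c\ne b$, Cramer's rule shows that its entries are ratios as in Lemma \ref{exch}. Therefore
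\begin{equation}\label{transfer}
\E\|G_{ca}G_{ba}^{-1}\|\le Ce^{\varrho(b,c)/2},\qquad a,b,c\in\Lambda .
\end{equation}
We put $F_{ba}=G_{ba}G_{aa}^{-1}$.

Next, $1/G(x,y)-H(y,x)$ does not depend on $H(y,x)$, so
\begin{equation}\label{apriori}
\E|G(x,y)|\le Ce^{\varrho_{xy}/2}.
\end{equation}
The same bound holds for the inverse $G^{(x)}$ of $H$ with row and column $x$ removed. For $x\ne y$ we have $G(x,y)G(y,x)=G(x,x)(G(y,y)-G^{(x)}(y,y))$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{upper}
\E|G(x,y)G(y,x)|^{1/2}\le C\qquad\text{for all }x,y.
\end{equation}

\subsection{The diagonal blocks}
\begin{lemma}\label{diag}
We have $\sum_a\E\ln^+\|G_{aa}^{-1}\|\le Cn$ and $\sum_x\E\,|\ln|G(x,x)||\le Cn$.
\end{lemma}

\begin{proof}
For $\alpha\in\C^\Lambda$ put
\[
H^\alpha(x,y)=A(x,y)+\delta e^{\alpha_{[x]}\varrho_{xy}}Q(x,y),\qquad f(\alpha)=\E\ln|\det H^\alpha| .
\]
The determinant is affine in each diagonal entry, and the product of these entries has coefficient $1$. Applying $\E\ln|c\,g_{xx}+c'|\ge\ln|c|+\E\ln|g_{xx}|$ for one $x$ after the other, we get $f\ge-Cn$. Hadamard's inequality gives $f(\frac14\mathbf 1)\le Cn$, where $\mathbf 1=(1,\dots,1)$.

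The function $f$ is plurisubharmonic. It does not depend on $\operatorname{Im}\alpha$, by the rotation invariance of the $g_{xy}$. It is therefore convex on $\R^\Lambda$. With the standard basis $(e_a)$ we have $4\cdot\frac14\mathbf 1+\sum_a(-e_a)=0$, so
\begin{equation}\label{convex}
\sum_a\big(f(0)-f(-e_a)\big)\le4\big(f(\tfrac14\mathbf 1)-f(0)\big)\le Cn .
\end{equation}
The matrices $H$ and $H^{-e_a}$ have the same rows outside $a$. Their Schur complements on $\ell^2(I_a)$ are $G_{aa}^{-1}$ and $S_a=\sum_b(H^{-e_a})_{ab}F_{ba}$. By independence, (H1) and \eqref{transfer},
\[
\E\|S_a\|\le C\sum_be^{-3\varrho(a,b)/2}e^{\varrho(a,b)/2}\le C .
\]
Since $f(0)-f(-e_a)=\E\ln|\det G_{aa}^{-1}|-\E\ln|\det S_a|$, we obtain from \eqref{convex} that $\sum_a\E\ln|\det G_{aa}^{-1}|\le Cn$. Now
\[
\ln^+\|G_{aa}^{-1}\|\le\ln|\det G_{aa}^{-1}|+N\ln^+\|G_{aa}\| ,
\]
so the first claim follows from \eqref{apriori}. The second follows from the first, together with \eqref{entry}, \eqref{apriori} and $\|G_{aa}\|\ge\|G_{aa}^{-1}\|^{-1}$.
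\end{proof}

\section{Small singular values in one cell}\label{cell}

\begin{lemma}\label{small}
For $\eta\in]0,1]$ there are $s_*,c>0$ with the following property. Let $B$ be an $N\times N$ matrix with $\tr(BB^*+\eta^2N)^{-1}\ge1+\eta$, and let $X$ be standard. Then $M=B+X$ has at least $c\sqrt N$ singular values in $[0,s_*]$, with probability $1-\mO_\eta(N^{-1/2})$.
\end{lemma}

\begin{proof}
If $Y\ge0$ and $\Var Y\le v\,\E Y$, then
\begin{equation}\label{inv}
\E\frac1{1+Y}\le\frac{1+v}{1+\E Y}.
\end{equation}
This follows from the identity $\frac1{1+Y}=\frac1m-\frac{Y-\E Y}{m^2}+\frac{(Y-\E Y)^2}{m^2(1+Y)}$, where $m=1+\E Y$.

For $s\ge2$ put $v=2s^{-2}$, $T_s=\tr(MM^*+s^2)^{-1}$ and $\overline T_s=1+\E T_s$. By the Gaussian Poincar\'e inequality, \eqref{inv} applies to $Y=T_s$. It also applies to $Y=rRr^*$, if $0\le R\le s^{-2}$ and $r$ is a standard row plus a constant. In that case $\E Y\ge\tr R$.

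By unitary invariance we may take $B$ diagonal and non-negative. Let $r_i$ be the row $i$ of $M$, and let $M_i$ be $M$ without that row. Let $c_i$ be the column $i$ of $M_i$, and let $M_i'$ be $M_i$ without that column. Put $R_i=(M_i^*M_i+s^2)^{-1}$ and $R_i'=(M_i'M_i'^*+s^2)^{-1}$. The Schur complement formula and interlacing give
\[
s^2\big((MM^*+s^2)^{-1}\big)_{ii}=\frac1{1+r_iR_ir_i^*},\qquad
s^2(R_i)_{ii}=\frac1{1+c_i^*R_i'c_i},
\]
\[
T_s\le\tr R_i\le T_s+s^{-2},\qquad 1+\tr R_i'\ge1+T_s-s^{-2}\ge\frac{1+T_s}{1+v}.
\]
Using \eqref{inv} twice in each of the two identities, we find
\begin{equation}\label{Tup}
s^2\,\E T_s\le\frac{(1+v)^2N}{\overline T_s},\qquad
\E(R_i)_{ii}\le\frac{(1+v)^3}{s^2\overline T_s}.
\end{equation}
In particular $\E T_s\le2\sqrt N/s$. On the other hand, $\E\,r_iR_ir_i^*=\E\tr R_i+B_{ii}^2\,\E(R_i)_{ii}$. Jensen's inequality and \eqref{Tup} then yield
\[
s^2\overline T_s\ge(1+v)^{-3}\sum_i\Big(\overline T_s+\frac{B_{ii}^2}{s^2\overline T_s}\Big)^{-1},
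\quad\text{that is,}\quad
\sum_i\frac1{B_{ii}^2+s^2\overline T_s^2}\le(1+v)^3 .
\]
Fix $s$ so large that $(1+v)^3<1+\eta$. The assumption on $B$ forces $s\overline T_s\ge\eta\sqrt N$.

Put $s_*=8s/\eta$. The number of singular values in $[0,s_*]$ is at least $s^2(T_s-2T_{s_*})$. The variable $T_s-2T_{s_*}$ has mean $\ge\eta\sqrt N/(2s)-1$ and variance $\mO(\sqrt N)$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{prop}\label{noise}
Let $K\ge1$ be an integer and let $0<q<1$. Assume {\rm(H2)} and $W\ge W_0(\eta,K,q)$. There are deterministic invertible $n\times n$ matrices $E_b$, $b\in\Lambda$, with
\begin{equation}\label{comp}
\|E_bu\|^2\le\frac{2e^\kappa}{\eta}\|E_{b'}u\|^2\qquad\text{when }|b-b'|=1,
\end{equation}
such that the following holds on an enlarged probability space. For each $b$ there are a random unitary $N\times N$ matrix $U_b$ and an event ``$b$ is good'' of probability $1-q$. The triples formed by $H_b$, $U_b$ and this event are independent. Conditionally on $b$ being good, the first $2K$ rows of $U_bH_b$ are $g_1E_b,\dots,g_{2K}E_b$, where the $g_i$ are independent standard rows, independent of the remaining rows of $U_bH_b$.
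\end{prop}

\begin{proof}
We treat each cell separately. Put $\theta=(1+\eta)^{-1}$ and write $\Xi_b=\sqrt\theta\,BJ$, with $B$ of size $N\times N$ and $JJ^*=1$. By (H2), $B$ satisfies the assumption of Lemma \ref{small}. Let $T=(1-\theta J^*J)^{1/2}$, so that $JT=\sqrt{1-\theta}\,J$. We may realize the matrix $X$ in \eqref{rows} as $\sqrt\theta\,X_1J+X_2T$, with $X_1$, $X_2$ independent and standard. Then
\[
H_b=(\eta^{-1/2}MJ+X_2)E_b,\qquad M=B+X_1,\quad E_b=TD_b .
\]
Since $\eta/2\le T^2\le1$, we have \eqref{comp}.

Condition on $M$. Choose a unitary $U$ such that the norms of the rows of $UM$ are the singular values $s_i$ of $M$. Multiply the rows of $U$ by independent uniform phases. The rows of $U(\eta^{-1/2}MJ+X_2)$ are then independent, with the laws of $e^{i\phi}w_i+g$. Here $g$ is standard, $\phi$ is uniform and $\|w_i\|^2=s_i^2/\eta$. With respect to the law of $g$, such a row has the density
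\[
\zeta\mapsto\frac1{2\pi}\int_0^{2\pi}e^{2\operatorname{Re}(e^{-i\phi}(\zeta|w_i))-\|w_i\|^2}d\phi\ \ge\ e^{-s_i^2/\eta},
\]
by Jensen's inequality. It can therefore be generated by tossing a coin with success probability $e^{-s_i^2/\eta}$. In case of success we draw a standard row, and otherwise we draw from the remaining part of the law.

By Lemma \ref{small}, the probability of at least $2K$ successes tends to $1$ as $N\to\infty$. With one more independent coin we select a subevent of probability exactly $1-q$, on which we call $b$ good. On that event we let $U_b$ be $U$ with $2K$ successful rows moved to the top. Otherwise $U_b=U$.
\end{proof}

We call these $2K$ rows the \emph{noise rows} of the good cell $b$. The set of good cells is denoted by $\cG$.

\section{The law of the null vector}\label{null}

For $a\in\cG$, delete the first noise row of the cell $a$. The other $n-1$ rows of the matrices $U_bH_b$ have a one-dimensional kernel $\C u^a\subset\cN_a$. Let $f_a$ be the law of this line, conditionally on $a\in\cG$.

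For Hermitian forms $h_1,\dots,h_m$ on $\C^m$, let $\cD(h_1,\dots,h_m)$ be the coefficient of $t_1\cdots t_m$ in $\det(\sum t_jh_j)$. It is symmetric and multilinear. If all $h_j\ge0$, it equals $\E|\det|^2$ for a matrix with independent centered Gaussian rows of covariances $h_j$, as one sees by expanding the determinant. In that case $\cD\ge0$.

\begin{lemma}\label{KR}
Let $\ell_1,\dots,\ell_m$ be independent centered complex Gaussian linear forms on $\C^{m+1}$, with $\sigma_j(u)=\E|\ell_j(u)|^2$ positive definite. Their common zero $u=(1,w)$ has the density $\pi^{-m}\cD(h_1(w),\dots,h_m(w))$ in $w\in\C^m$, where
\begin{equation}\label{hform}
h_j(w)(\zeta)=\min_{c\in\C}\frac{\sigma_j((0,\zeta)-cu)}{\sigma_j(u)},\qquad\zeta\in\C^m .
\end{equation}
\end{lemma}

\begin{proof}
The Gaussian map $\Phi(w)=(\ell_j(1,w))_j$ is smooth and has a non-degenerate law at every point. Almost surely it has exactly one zero, which is non-degenerate. By the Kac--Rice formula \cite[Theorem 6.2]{AzWs09}, the density of the zero at $w$ is the density of $\Phi(w)$ at $0$, times $\E[|\det\Phi'|^2\mid\Phi(w)=0]$. The first factor is $\prod(\pi\sigma_j(u))^{-1}$. After conditioning, the rows of $\Phi'$ remain independent and centered, and their covariances are the numerators in \eqref{hform}.
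\end{proof}

Put
\begin{equation}\label{Theta}
\Theta_0=(2e^\kappa/\eta)^2,\qquad \epsilon=\frac1{2d\Theta_0},\qquad\Theta=2d(1+\Theta_0).
\end{equation}
Let $\Delta\varphi(b)=\sum_{b'\in\Lambda,\,|b'-b|=1}(\varphi(b')-\varphi(b))$, and let $k(b,y)$ be the matrix of $(1-\epsilon\Delta)^{-1}$. It is stochastic, with positive entries. Its defining equation gives $(1+2d\epsilon)k(b,y)\ge\epsilon k(b',y)$ for neighbors $b$, $b'$. Hence
\begin{equation}\label{harnack}
k(b',y)\le\Theta^{|b-b'|}k(b,y),\qquad b,b',y\in\Lambda .
\end{equation}

For $a\in\cG$, draw independently $2K$ points with law $k(b,\cdot)$ for each $b\in\cG\setminus\{a\}$, and $2K-1$ points with law $k(a,\cdot)$. Let $\mathbf Y$ be the resulting multiset, in which the origin of each point is forgotten, and let $\nu_{\cG,a}$ be its law. Let $\nu_a$ be the joint law of $(\cG,\mathbf Y)$, conditionally on $a\in\cG$.

\begin{prop}\label{markov}
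There is a Markov kernel, independent of $a$, which maps $\nu_a$ to $f_a$ for every $a\in\Lambda$.
\end{prop}

\begin{proof}
Condition on $\cG$ and on all the rows that are not noise rows. The common kernel $V$ of those rows has dimension $m+1=2K|\cG|$. Choose a basis of $V$ measurably. For every $b\in\Lambda$, define $h_b(w)$ by \eqref{hform}, using the form $\|E_bu\|^2$ on $V$. By Lemma \ref{KR},
\begin{equation}\label{dens}
\pi^{-m}\cD(h_{b_1},\dots,h_{b_m})
\end{equation}
is a probability density for all $b_1,\dots,b_m\in\Lambda$. It is the conditional density of $\C u^a$ when the list $(b_j)$ contains $a$ exactly $2K-1$ times and every other good cell $2K$ times.

By \eqref{comp}, $h_{b'}\le\Theta_0h_b$ for neighbors. Consequently
\[
h_b':=((1-\epsilon\Delta)h)_b\ge0,\qquad h_b=\sum_yk(b,y)h_y' .
\]
Thus $\pi^{-m}\cD(h'_{y_1},\dots,h'_{y_m})\ge0$ for all $y_1,\dots,y_m$. Each $h_y'$ is a combination of the $h_b$ with constant coefficients of sum $1$, so by multilinearity this function has integral $1$. By symmetry it depends only on the multiset $\{y_j\}$. Finally, \eqref{dens} is its average over independent points $y_j\sim k(b_j,\cdot)$.

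The kernel is now as follows. Given $(\cG,\mathbf Y)$, draw the rows that are not noise rows from their law given $\cG$. Then draw a line in $V$ with the density $\pi^{-m}\cD((h_y')_{y\in\mathbf Y})$.
\end{proof}

\section{Hiding the missing point}\label{hide}

\subsection{Paths with few intersections}
Call $S\subset\Z^d$ \emph{$M$-thin} if every ball of radius $r\ge1$ contains at most $Mr$ points of $S$. In this subsection the constants depend only on $d$.

\begin{lemma}\label{path1}
For every $v\in\Z^d$ there is a random nearest neighbor path $\Gamma_v$ from $0$ to $v$, which is $C$-thin and stays within distance $C|v|$ of $0$, such that
\[
\E\Big(1+\frac1{CM}\Big)^{|\Gamma_v\cap S|}\le2\qquad\text{for every $M$-thin set $S$, $M\ge1$.}
\]
\end{lemma}

\begin{proof}
The case $v=0$ is trivial. By symmetry let $v=(m,v')$, with $m=\max_j|v_j|\ge1$. For $0\le s\le m$ put
\[
X(s)=\frac smv'+\sum_{j\ge0}\sum_{i\in\Z}2^{3j/4}\,U_{j,i}\,\big(1-|2^{-j}s-i|\big)_+ .
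\]
Here we keep only the terms supported in $[0,m]$, and the $U_{j,i}$ are independent and uniform in $[-1,1]^{d-1}$. The function $X$ is $C$-Lipschitz. Let $\Gamma_v$ join the points $(s,\lfloor X(s)\rfloor)$, $s=0,\dots,m$, by shortest lattice paths. Every $w=(s,w')\in\Gamma_v$ satisfies $0\le s\le m$ and $|w'-X(s)|\le C$. This gives the two deterministic properties.

Let $w_l=(s_l,w_l')$, $1\le l\le k$, with $0\le s_1\le\dots\le s_k\le m$. Put $w_0=0$, $s_0=0$ and $r_l=\min(s_l-s_{l-1},m-s_l)$. If $r_l\ge2$, choose $j$ with $2^{j+1}\le r_l<2^{j+2}$, and $i$ with $|2^{-j}s_l-i|\le1/2$. The coefficient of $U_{j,i}$ is then at least $2^{3j/4}/2$ in $X(s_l)$, and it vanishes in $X(s_1),\dots,X(s_{l-1})$. Given all the other variables, the event $|w_l'-X(s_l)|\le C$ has probability at most $C2^{-3j(d-1)/4}\le Cr_l^{-3/2}$. Integrating in the order $l=k,\dots,1$, we get
\[
\Pb(w_1,\dots,w_k\in\Gamma_v)\le\prod_{l}C(1+r_l)^{-3/2}.
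\]
If the left hand side is positive, then $|w_l-w_{l-1}|\le C(1+s_l-s_{l-1})$ and $|w_l-v|\le C(1+m-s_l)$. So it is at most
\[
\prod_lC\big((1+|w_l-w_{l-1}|)^{-3/2}+(1+|w_l-v|)^{-3/2}\big).
\]
Summation over $w_k,\dots,w_1\in S$ gives at most $(C'M)^k$. Hence
\[
\E(1+t)^{|\Gamma_v\cap S|}=\sum_{S'\subset S}t^{|S'|}\,\Pb(S'\subset\Gamma_v)\le\sum_{k\ge0}(tC'M)^k\le2
\]
for $0\le t\le1/(2C'M)$.
\end{proof}

\begin{lemma}\label{path2}
There are $\epsilon_0>0$ and, for $a,c\in\Lambda$, a random self-avoiding path $\gamma_{ac}$ in $\Lambda$ from $a$ to $c$, such that two independent such paths satisfy
\begin{equation}\label{eit}
\E(1+\epsilon_0)^{|\gamma_{ac}\cap\gamma_{a'c'}|}\le2 .
\end{equation}
Moreover, if $B\subset\Lambda$ is a box with sides $\le\ell$ and $a',c'\in B$, then
\begin{equation}\label{meet}
\sum_{a,c\in B}\Pb(\gamma_{ac}\cap\gamma_{a'c'}\ne\emptyset)\le C\ell^{d+2}.
\end{equation}
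\end{lemma}

\begin{proof}
Tile $\Z^d$ by translates of $\Lambda$, and let $\varphi:\Z^d\to\Lambda$ be the folding map given by reflections in the faces of the tiles. It is an isometry on each tile, and it maps neighbors to neighbors or to the same point. Let $\gamma_{ac}$ be $\varphi(a+\Gamma_{c-a})$ with its loops erased.

All the paths $a+\Gamma_{c-a}$ lie in a fixed union of $\mO(1)$ tiles. The part $S$ of $\varphi^{-1}(\gamma_{a'c'})$ in these tiles is $C$-thin, and $|\gamma_{ac}\cap\gamma_{a'c'}|\le|(a+\Gamma_{c-a})\cap S|$. Thus \eqref{eit} follows from Lemma \ref{path1}. For $a',c'\in B$ we have $|S|\le C\ell$. For each $w\in\Z^d$,
\[
\sum_{a,c\in B}\Pb(w\in a+\Gamma_{c-a})\le\sum_{|v|\le d\ell}\E|\Gamma_v|\le C\ell^{d+1},
\]
and \eqref{meet} follows.
\end{proof}

\subsection{A total variation estimate}
For $B\subset\Lambda$ put $\nu_B=|B|^{-1}\sum_{a\in B}\nu_a$, and define $f_B$ in the same way. For measures, $\|\cdot\|$ is the total variation norm.

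\begin{prop}\label{tv}
Let $0<\vartheta<(d-2)/2$ and $q=1/(2\Theta^2)$. There are $K$ and $C$, depending only on $d$, $\Theta$ and $\vartheta$, such that
\[
\|\nu_B-\nu_{\widehat B}\|\le C\ell^{-\vartheta}
\]
for all boxes $B\subset\widehat B\subset\Lambda$ with side lengths in $[\ell/4,\ell]$.
\end{prop}

\begin{proof}
\emph{Step 1: moving the missing point.}
Fix $\cG$. Let $Y_{b,i}\sim k(b,\cdot)$, $b\in\cG$, $1\le i\le2K$, be independent, and let $\E_Y$ be the corresponding expectation. Let $\gamma$ be a self-avoiding path from $a\in\cG$ to $c\in\cG$, and let $a=b_0,b_1,\dots,b_m=c$ be its good cells in order. Put
\[
Z_\gamma=\prod_{j=0}^{m-1}\frac1K\sum_{i=1}^K\frac{k(b_{j+1},Y_{b_j,i})}{k(b_j,Y_{b_j,i})} .
\]
This is a probability density. It chooses one variable in each $b_j$, $j<m$, and changes its law to $k(b_{j+1},\cdot)$. The net effect is one variable fewer with law $k(a,\cdot)$ and one more with law $k(c,\cdot)$. Define $Z_\gamma'$ in the same way with the indices $K<i\le2K$. Let $Z_{ac}$, $Z'_{ac}$ be the averages over $\gamma=\gamma_{ac}$.

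For $o\in\cG$, let $\mathbf Y^o$ be the multiset of all variables except $Y_{o,2K}$. Neither $Z_{ac}$ nor $Z'_{co}$ involves that variable. Hence $\mathbf Y^o$ has the law $\nu_{\cG,c}$ under the density $Z'_{co}$, and the law $\nu_{\cG,a}$ under the density $Z_{ac}Z'_{co}$.

\smallskip
\emph{Step 2: second moments.}
Put $\chi(a,c;a',c')=\E_Y[Z_{ac}Z_{a'c'}]$ if the four cells are good, and $\chi=1$ otherwise. Choose $r>1$ with $(1-1/r)(d-2)\ge2\vartheta$. We claim that for $K$ large,
\begin{equation}\label{chi}
\big(\E_\cG|\chi(a,c;a',c')-1|^2\big)^{1/2}\le2\,\Pb(\gamma_{ac}\cap\gamma_{a'c'}\ne\emptyset)^{1-1/r}.
\end{equation}
For fixed paths, $\E_Y[Z_\gamma Z_{\gamma'}]$ is a product over the good cells. The factor of $b$ is $1$, unless $b$ has good successors $b_+$ on $\gamma$ and $b_+'$ on $\gamma'$. In that case, by \eqref{harnack}, it is
\[
1-\frac1K+\frac1K\sum_y\frac{k(b_+,y)k(b'_+,y)}{k(b,y)}\le1+\frac{\Theta^{r_b}}K .
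\]
Here $r_b$ is the number of steps along $\gamma$ from $b$ to the next good cell, or to the end of $\gamma$ if there is none. It follows that
\[
|\E_Y[Z_\gamma Z_{\gamma'}]-1|\le1_{\{\gamma\cap\gamma'\ne\emptyset\}}\Psi,\qquad
\Psi=\prod_{b\in\gamma\cap\gamma'\cap\cG,\ b\ne c}\Big(1+\frac{\Theta^{r_b}}K\Big).
\]
Reveal $\cG$ along $\gamma$, one cell at a time. Given the states up to and including $b$, we have $\Pb(r_b>j)\le q^j$. So the conditional mean of $\Theta^{2r_b}$ is at most $2\Theta^2$. Successive conditioning gives
\[
\E_\cG\Psi^2\le(1+6\Theta^2/K)^{|\gamma\cap\gamma'|}.
\]
Fix $K$ with $(1+6\Theta^2/K)^{r/2}\le1+\epsilon_0$. Then \eqref{chi} follows from \eqref{eit} and the inequalities of Minkowski and H\"older.

\smallskip
\emph{Step 3: averaging.}
The measure $\nu_B$ is obtained from the unconditioned law of $\cG$ and the kernel
\[
\frac{|B\cap\cG|}{(1-q)|B|}\ \av_{a\in B\cap\cG}\nu_{\cG,a},
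\]
where $\av$ denotes the average. The prefactor differs from $1$ by $\mO(\ell^{-d/2})$ in $L^1$, and the same holds for $\widehat B$. By Chebyshev's inequality, the event $\mathcal E=\{|B\cap\cG|\ge|B|/2\}$ has probability $1-\mO(\ell^{-d})$. It therefore suffices to show that $\E_\cG[1_{\mathcal E}\Delta_\cG^2]\le C\ell^{-2\vartheta}$, where
\[
\Delta_\cG=\Big\|\av_{a\in B\cap\cG}\nu_{\cG,a}-\av_{c\in\widehat B\cap\cG}\nu_{\cG,c}\Big\| .
\]
Let $a,a'$ run over $B\cap\cG$ and $c,c',o$ over $\widehat B\cap\cG$. By Step 1 and the independence of the two groups of variables, for every $o$,
\[
\Delta_\cG^2\le\E_Y\Big(\av_{a,c}\,(Z_{ac}-1)Z'_{co}\Big)^2
=\av_{a,c,a',c'}\big(\chi(a,c;a',c')-1\big)\,\chi(c,o;c',o).
\]
Average over $o$ and take absolute values. On $\mathcal E$ we may then extend all five averages to $\widehat B$, at the cost of a constant factor. By \eqref{chi}, the last factor $\chi$ has $L^2$ norm at most $3$. Using the Cauchy--Schwarz inequality, \eqref{chi}, concavity and \eqref{meet}, we obtain
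\[
\E_\cG[1_{\mathcal E}\Delta_\cG^2]\le C\Big(\av_{a,c,a',c'\in\widehat B}\Pb(\gamma_{ac}\cap\gamma_{a'c'}\ne\emptyset)\Big)^{1-1/r}\le C\ell^{-2\vartheta}.\qedhere
\]
\end{proof}

\section{Lower bounds on the Green function}\label{lb}

We prove Theorem \ref{main2}. The parameters are chosen in the following order. The set $\cK$ determines $\eta$ in (H2), and hence $\Theta$ in \eqref{Theta}. By \eqref{beta} we can fix $\vartheta<(d-2)/2$ and $r>1$ with
\begin{equation}\label{expo}
\beta<\vartheta(1-1/r).
\end{equation}
Proposition \ref{tv} then gives $q$ and $K$, and Proposition \ref{noise} gives $W_0$. None of these depends on $L$. Since a Markov kernel does not increase the total variation, Propositions \ref{markov} and \ref{tv} imply
\begin{equation}\label{tvf}
\|f_B-f_{\widehat B}\|\le C\ell^{-\vartheta}.
\end{equation}

Put $t_b(u)=\ln\|u|_{I_b}\|$ and $t_B=\av_{b\in B}t_b$. Differences of these functions depend only on the line $\C u$. As $u^a\in\cN_a$, we get from \eqref{transfer} and \eqref{logmom} that
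\begin{equation}\label{osc}
\|t_b-t_c\|_{L^r(f_a)}\le C(1+\varrho(b,c))\qquad\text{for all }a,b,c\in\Lambda .
\end{equation}

Let $\mathcal B_0=\{\Lambda\}$. We obtain the partition $\mathcal B_{j+1}$ from $\mathcal B_j$ by halving, as evenly as possible, every side of length $\ge2$. We stop at the partition $\mathcal B_J$ into single cells. With $\ell_j=\lceil2^{-j}L\rceil$, the boxes of $\mathcal B_j$ and $\mathcal B_{j+1}$ have sides in $[\ell_j/4,\ell_j]$. Put
\[
S_j=\sum_{B\in\mathcal B_j}\frac{|B|}{|\Lambda|}\int(t_B-t_\Lambda)\,df_B ,
\]
so that $S_0=0$. Let $\widehat B\in\mathcal B_j$ be the parent of $B\in\mathcal B_{j+1}$. Both $f_{\widehat B}$ and $t_{\widehat B}$ are the averages over the children of $\widehat B$, with weights $|B|/|\widehat B|$. Therefore
\[
S_{j+1}-S_j=\sum_{B\in\mathcal B_{j+1}}\frac{|B|}{|\Lambda|}\int(t_B-t_{\widehat B})\,d(f_B-f_{\widehat B}).
\]
By H\"older's inequality, \eqref{tvf} and \eqref{osc}, each integral is bounded in absolute value by
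\[
\|t_B-t_{\widehat B}\|_{L^r(f_B+f_{\widehat B})}\,\|f_B-f_{\widehat B}\|^{1-1/r}\le C\ell_j^{\beta-\vartheta(1-1/r)} .
\]
By \eqref{expo} the sum over $j$ is bounded uniformly in $L$. Hence
\begin{equation}\label{key}
S_J=\frac1{|\Lambda|^2}\sum_{a,b}\int(t_a-t_b)\,df_a\le C .
\end{equation}

Now $t_b(u^a)-t_a(u^a)\le\ln\|F_{ba}\|$. The matrix $F_{ba}$ depends only on the rows outside $a$, so it is independent of the event $a\in\cG$. Thus \eqref{key} gives
\[
\frac1{|\Lambda|^2}\sum_{a,b}\E\ln\|F_{ba}\|\ge-C .
\]
We have $\|G_{ba}\|\ge\|F_{ba}\|/\|G_{aa}^{-1}\|$. With Lemma \ref{diag} and \eqref{entry}, it follows that
\[
\frac1{n^2}\sum_{x,y}\E\ln|G(x,y)G(y,x)|=\frac2{n^2}\sum_{x,y}\E\ln|G(y,x)|\ge-C .
\]
By \eqref{upper}, $\E\ln^+|G(x,y)G(y,x)|\le C$. This proves Theorem \ref{main2}.\qed

\section{Counting extended eigenvectors}\label{ce}

\subsection{From the Green function to the eigenvectors}
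Fix $x$, and let $\psi$ be the density of $h=\delta Q(x,x)$. We can write $1/G(z)(x,x)=h-\Phi_x(z)$, where $\Phi_x$ is a non-constant rational function which does not depend on $h$. The rational functions
\[
X_{xy}(z)=\frac{G(x,y)G(y,x)}{G(x,x)^2}
\]
do not depend on $h$ either, since they are built from cofactors that omit the entry $(x,x)$. Below, $dz$ is the Lebesgue measure on $\C$.

\begin{lemma}\label{palm}
For every Borel function $\varphi\ge0$ on $\C$,
\[
\E\sum_{\lambda\in\Omega}|\pi_\lambda(x)|^2\,\varphi\Big(\frac{\pi_\lambda(y)}{\pi_\lambda(x)}\Big)
=\int_\Omega\E\big[\psi(\Phi_x(z))\,\varphi(X_{xy}(z))\big]\,dz .
\]
\end{lemma}

\begin{proof}
The law of $P^\delta$ has a density. So almost surely its eigenvalues are simple, and none of them is an eigenvalue of the matrix with row and column $x$ removed. They are then the solutions of $\Phi_x(\lambda)=h$. From $G(z)=\sum\Pi_\lambda/(\lambda-z)$, with $\Pi_\lambda$ of rank one, we get
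\[
\pi_\lambda(x)=1/\Phi_x'(\lambda),\qquad X_{xy}(\lambda)=\pi_\lambda(y)/\pi_\lambda(x).
\]
Integrate first in $h$, and apply the area formula to $h=\Phi_x(z)$, whose Jacobian is $|\Phi_x'|^2$.
\end{proof}

Take $\varphi=1$. The function $\psi$ is bounded, continuous and positive, and $|\Phi_x|\le|h|+1/|G(x,x)|$. By Lemma \ref{diag} and Markov's inequality, $n^{-1}\sum_x\E\psi(\Phi_x)\ge1/C$. So for any compact $\cK$ and all $\Omega\subset\cK$,
\begin{equation}\label{norm}
\cC_\Omega(x,x)\le C|\Omega|,\qquad
\E\sum_{\lambda\in\Omega}m_\lambda=\sum_x\cC_\Omega(x,x)\ge\frac{n|\Omega|}C .
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Take $\varphi(w)=\ln^+(1/|w|)$ in Lemma \ref{palm}. By Theorem \ref{main2} and Lemma \ref{diag},
\[
\E\sum_{\lambda\in\Omega}\sum_x|\pi_\lambda(x)|^2\,\frac1n\sum_y\ln^+\frac{|\pi_\lambda(x)|}{|\pi_\lambda(y)|}\le Cn|\Omega| .
\]
Put $\overline\pi_\lambda=n^{-1}\sum_y|\pi_\lambda(y)|$. By Jensen's inequality, the average over $y$ is at least $\ln^+(|\pi_\lambda(x)|/\overline\pi_\lambda)$.

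Suppose that $\cP_\lambda\le\varepsilon n$, that is, $n\overline\pi_\lambda^2\le\varepsilon m_\lambda$. The sites with $|\pi_\lambda(x)|\le\overline\pi_\lambda/(2\varepsilon)$ contribute at most $n\overline\pi_\lambda^2/(2\varepsilon)\le m_\lambda/2$ to $m_\lambda$. Hence, for $\varepsilon\le1/4$,
\[
\frac12\ln\frac1{2\varepsilon}\ \E\sum_{\lambda\in\Omega,\ \cP_\lambda\le\varepsilon n}m_\lambda\le Cn|\Omega| .
\]
With \eqref{norm} this gives \eqref{m2}, which is trivial for $\varepsilon>1/4$.

We have $\sum_{x,y}\cC_\Omega(x,y)=\E\sum_{\lambda\in\Omega}\cP_\lambda m_\lambda$. So \eqref{m1} follows from \eqref{norm}, from $\cP_\lambda\le n$, and from \eqref{m2} with a small fixed $\varepsilon$. Finally $\sum_x\pi_\lambda(x)=1$, so $m_\lambda\ge1/\cP_\lambda$. Then \eqref{m3} follows from \eqref{m2} with $\varepsilon=M/n$ and from \eqref{norm}.\qed

\subsection{Proof of Proposition \ref{loc}}
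The lower bound is \eqref{norm}. For the upper bound, fix $y$ and start from
\[
zG(x,y)=\sum_wP^\delta(x,w)G(w,y)-1_{\{x=y\}}.
\]
The cofactor in $G(w,y)$ omits the column $w$. As a function of $g=g_{xw}$ we thus have $G(w,y)=c/(g-c')$. Both $\E(|g|/|g-c'|)$ and $\E(1/|g-c'|)$ are comparable to $1/(1+|c'|)$. Therefore the function $\rho(x)=\E|G(x,y)|$, which is finite by \eqref{apriori}, satisfies
\[
|z|\rho(x)\le1_{\{x=y\}}+C\sum_we^{-\varrho_{xw}/2}\rho(w),
\]
with $C$ independent of $z$ and $L$. Evaluating at a maximum point of $\rho(x)e^{\varrho_{xy}/4}$, we get $\E|G(x,y)|\le e^{-\varrho_{xy}/4}$ for $|z|\ge R$, if $R$ is large.

The mean of $|G(x,x)|=|h-\Phi_x|^{-1}$ over $h$ is at least $1/(C(1+|\Phi_x|))$, hence at least $\psi(\Phi_x)/C$. It follows that
\[
\E\big[\psi(\Phi_x)|X_{xy}|^{1/2}\big]\le C\,\E|G(x,y)G(y,x)|^{1/2}\le Ce^{-\varrho_{xy}/4}.
\]
Put $J_s=\int_\Omega\E[\psi(\Phi_x)|X_{xy}|^s]\,dz$. By Lemma \ref{palm} and \eqref{norm}, $J_1=\cC_\Omega(x,y)$ and $J_2=\cC_\Omega(y,y)\le C|\Omega|$. H\"older's inequality gives $J_1\le J_{1/2}^{2/3}J_2^{1/3}\le C|\Omega|e^{-\varrho_{xy}/6}$.\qed

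\section{Convergence of the empirical measure}\label{emp}

We finish with the Weyl law quoted after Proposition \ref{loc}. Let $\xi=n^{-1}\E\sum_\lambda\delta_\lambda$ be the mean empirical measure of $P^\delta$.

\begin{prop}
For every bounded continuous function $\varphi$ on $\C$,
\[
\lim_{\delta\to0}\ \limsup_{W\to\infty}\ \sup_L\Big|\int\varphi\,d\xi-\int\varphi\,d\mu\Big|=0 .
\]
\end{prop}

\begin{proof}
Write $U_\xi(z)=\int\ln|z-w|\,\xi(dw)=n^{-1}\E\ln|\det(P^\delta-z)|$. By rotation invariance and subharmonicity, $\E\ln|\det|$ does not increase when some of the Gaussian entries are replaced by $0$. We do this for all entries between different cells, and then eliminate the cells one at a time. The determinant becomes $\prod_b\det(S_b+\delta Q_{bb})$. Here $S_b$ is independent of $Q_{bb}$, and $S_b-(C_W-z)$ has rank $\mO(W^{d-1})$.

By unitary invariance we may take $S_b=\operatorname{diag}(s_j)$, with $0\le s_1\le\dots\le s_N$. Let $0<t<1$ and $k=\lceil tN\rceil$. Keep the noise only in the upper left $k\times k$ corner, and denote the corners by $S'$, $Q'$. The function $\zeta\mapsto\E\ln|\det(\zeta S'+\delta Q')|$ is radial and subharmonic, so its minimum is at $\zeta=0$. Hence, with a universal $c>0$,
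\[
\E\big[\ln|\det(S_b+\delta Q_{bb})|\ \big|\ S_b\big]\ge k\ln(c\delta\sqrt t)+\sum_{j>k}\ln s_j .
\]
Compare the $s_j$ with the singular values of $C_W-z$ by interlacing. Letting $W\to\infty$ and then $t\to0$, we find for every $\delta>0$ that
\begin{equation}\label{potlow}
\liminf_{W\to\infty}\ \inf_LU_\xi(z)\ge U_\mu(z)\qquad\text{for almost every }z .
\end{equation}
On the other hand, Schur's inequality gives, with $C$ independent of $W$ and $L$,
\[
\int|w|^2d\xi\le n^{-1}\E\|P^\delta\|_{\mathrm{HS}}^2\le\int|w|^2d\mu+C\delta^2 .
\]
So the measures $\xi$ are tight, and their potentials converge in $L^1_{\mathrm{loc}}$ along weakly convergent sequences. Let $\xi'$ be any limit point, as first $W\to\infty$ and then $\delta\to0$. By \eqref{potlow}, $U_{\xi'}\ge U_\mu$ almost everywhere. Computing with circular means,
\[
\int_\C(U_{\xi'}-U_\mu)\,dz=\frac\pi2\Big(\int|w|^2d\xi'-\int|w|^2d\mu\Big)\le0 .
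\]
Thus $U_{\xi'}=U_\mu$ almost everywhere, and $\xi'=\mu$.
\end{proof}

\end{document}
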